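\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
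\newcommand{\Ah}{\widehat{A}}

\title{Non-Collapsed Almost Ricci-Flat Spin Manifolds\\ without Special Holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}\begin{minipage}{0.86\textwidth}
\small\textbf{Abstract.} Kapovitch and Lott showed that a non-collapsed almost Ricci-flat spin
four-manifold with non-zero $\Ah$-genus carries a Ricci-flat metric. We prove that the
corresponding statement is false in every dimension $4k\ge8$. In each of these dimensions we
construct infinitely many homotopy types of closed simply connected spin manifolds with
$\Ah$-genus $2^k$ that have metrics of diameter one, with a fixed lower volume bound and
arbitrarily small Ricci curvature, and have no metric of non-negative scalar curvature. The
manifolds are K3 bundles over products of K3 surfaces. Their metrics come from a resolution
theorem: the Eguchi--Hanson spaces that resolve the singular set of a product Einstein orbifold
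may be rotated by any harmonic map to the two-sphere, at an arbitrarily small cost in the supremum
norm of the Einstein equation. As an application, we obtain infinitely many homotopy types of
simply connected six-manifolds with the same Betti numbers, a common lower volume bound, and
arbitrarily pinched positive Ricci curvature.
\end{minipage}\end{center}

\tableofcontents

\section{Introduction}\label{sec:intro}

This paper concerns closed manifolds whose Ricci curvature can be made uniformly small while the
diameter stays bounded and the volume stays away from zero. On a spin manifold with non-zero
$\Ah$-genus such metrics have almost parallel spinors, and one may expect an exact metric of
special holonomy. We show that above dimension four there need not be one. The metrics degenerate
to a Ricci-flat orbifold, and the bubbles along its singular set can form a twisted bundle. The
twist costs arbitrarily little Ricci curvature, but it changes the cohomology ring.

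\subsection{The Problem and Its Setting}\label{sec:problem}

A non-collapsed almost flat manifold carries a flat metric. Kapovitch and Lott \cite{KL19} asked
for an analogue with the Ricci curvature in place of the sectional curvature. A lower volume bound
is needed, by the collapsing examples of Anderson \cite{And92}. The natural class in which to look
for a positive answer is that of spin manifolds with non-zero $\Ah$-genus. There the index theorem
supplies a harmonic spinor, and every Ricci-flat metric has special holonomy \cite{Hit74,Wan89}.

\begin{problem}[Ricci Pinching for Spin Manifolds]\label{prob:KL}
Let $n$ be a positive multiple of $4$ and $v>0$. Is there $\varepsilon=\varepsilon(n,v)>0$ such
that every closed Riemannian spin $n$-manifold $(M,g)$ with $\Ah(M)\ne0$ and
\begin{equation}\label{eq:pinching}
\vol(M,g)\ge v\,\diam(M,g)^n,\qquad \sup_M|\Ric(g)|\,\diam(M,g)^2\le\varepsilon
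\end{equation}
admits a Ricci-flat metric?
\end{problem}

For $n=4$ the answer is yes: Kapovitch and Lott proved that $M$ is diffeomorphic to a K3 surface
\cite{KL19}. In that dimension the limits of the metrics are orbifolds with isolated singular
points \cite{CN15}. In higher dimensions the singular set can have positive dimension, and to our
knowledge the problem has remained open.

\subsection{The Counterexamples and the Resolution Theorem}\label{sec:results}

The main theorem answers Problem~\ref{prob:KL} in all the remaining dimensions.

\begin{theorem}[Almost Ricci-Flat Manifolds without Special Holonomy]\label{thm:main}
For every $k\ge2$ there are $v>0$ and infinitely many closed simply connected spin manifolds $M$
of dimension $n=4k$, no two of them homotopy equivalent, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \emph{Topology.} We have $\Ah(M)=2^k$, and $M$ has the integral cohomology groups of a
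product of $k$ K3 surfaces.
\item \emph{Pinching.} For every $\varepsilon>0$ there is a smooth metric on $M$ that satisfies
\eqref{eq:pinching}.
\item \emph{Obstruction.} There is no metric of non-negative scalar curvature on $M$. In
particular there is no Ricci-flat metric.
\end{enumerate}
\end{theorem}

The metrics are provided by a result that holds for every Einstein constant. Let $B$ be a closed
manifold, and let $Z$ be a closed four-dimensional orbifold whose singular points $z_1,\dots,z_l$
are modelled on $\R^4/{\pm1}$. The orthogonal complex structures of $\R^4$ with a given
orientation form a two-sphere. Given smooth maps $\zeta_j\colon B\to S^2$, we blow up each point
$(b,z_j)$ of $B\times Z$ inside $\{b\}\times Z$, using the complex structure $\zeta_j(b)$. The
result is a closed manifold, the \emph{twisted resolution} of Definition~\ref{def:resolution}.

\begin{theorem}[Almost Einstein Resolutions]\label{thm:resolution}
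Suppose that $B$ and $Z$ carry Einstein metrics $g_B$ and $g_Z$ with the same Einstein constant
$\lambda$, and that the maps $\zeta_j$ are harmonic. Give $X:=B\times Z$ the product metric $g_X$,
and let $M$ be the twisted resolution. For every $\varepsilon>0$ there is a smooth metric $g$ on
$M$ that equals $g_X$ outside the $\varepsilon$-neighbourhood of the singular set and satisfies
\[
\sup_M|\Ric(g)-\lambda g|\le\varepsilon,\qquad |\vol(M,g)-\vol X|\le\varepsilon,\qquad
\diam(M,g)\le\diam X+\varepsilon .
\]
\end{theorem}

Theorem~\ref{thm:resolution} is proved in Section~\ref{sec:proofresolution}, and
Theorem~\ref{thm:main} in Section~\ref{sec:proofmain}.

\medskip
\emph{Application: pinched positive Ricci curvature.}
Ozuch asked whether $S^4/{\pm1}$ can be desingularized with Eguchi--Hanson spaces by metrics whose
Ricci curvature tends to $3$ uniformly \cite[Section~7.3]{Ozu22}. This is the case of
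Theorem~\ref{thm:resolution} in which $B$ is a point. Taking a two-sphere for $B$ gives the
following.

\begin{theorem}[Pinched Six-Manifolds]\label{thm:six}
There are infinitely many closed simply connected six-manifolds with $b_2=3$, $b_3=0$ and
torsion-free homology, no two of them homotopy equivalent, each of which carries, for every
$\varepsilon>0$, a metric $g$ with
\[
(3-\varepsilon)g\le\Ric(g)\le(3+\varepsilon)g,\qquad \vol(g)\ge\tfrac{16}{9}\pi^3-\varepsilon .
\]
\end{theorem}

In dimension four such bounds allow only finitely many diffeomorphism types \cite{CN15}. The
failure of finiteness under bounded Ricci curvature in higher dimensions is attributed to
unpublished work of Hein and Naber. Theorem~\ref{thm:six} adds the pinching and keeps the homology
groups fixed. It is proved in Section~\ref{sec:six}.

\subsection{Proof Strategy}\label{sec:strategy}

The argument has three steps. All the metrics are given by formulas in terms of $g_B$, $g_Z$ and
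the maps $\zeta_j$.

\emph{Rotating the bubble (Section~\ref{sec:deformations}).}
Let an Eguchi--Hanson space rotate at constant speed along a flat factor. In a co-rotating frame
this is a Kaluza--Klein metric whose field strength is one of the parallel K\"ahler forms. A
self-dual field has no stress-energy, a classical fact for which we refer to \cite{LeB10}. For
this reason a conformal change of the bubble suffices to make the metric Ricci-flat to second
order in the speed. Another explicit deformation supplies the Einstein constant.

\emph{Gluing (Section~\ref{sec:gluing}).}
For a general map $\zeta$ there is also an acceleration term, which vanishes when $\zeta$ is
harmonic. Seen from far away, the bundle of deformed bubbles is a smooth orbifold metric. Along
the singular set it has the same $1$-jet and the same Ricci tensor as $g_X$, but in general a
different Weyl tensor. The curvature at a singular point is what obstructs an exact Einstein
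resolution in the work of Biquard \cite{Biq13}. Here the difference is removed by a logarithmic
cut-off, at a small cost in Ricci curvature. Such cut-offs are a standard device; see \cite{BH22}
for their use with curvature conditions.

\emph{The cohomology ring (Section~\ref{sec:topology}).}
We take $Z=T^4/{\pm1}$, let $B$ be a product of K3 surfaces, and twist one of the sixteen bubbles
by means of an elliptic fibration. The twist gives the exceptional divisor a non-zero cube. By the
classification of holonomy groups, a metric of non-negative scalar curvature would make $M$ a
product of K3 surfaces, whose cohomology ring contains no class with the properties of this
divisor.

\subsection{Scope and Inputs}\label{sec:scope}

The sectional curvatures of our metrics are unbounded as $\varepsilon\to0$. The limit in
Theorem~\ref{thm:main} is a hyperk\"ahler orbifold, so it is the passage from the limit back to
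the manifold that fails. We do not address the question of Lott \cite[Question~3]{Lot00}, which
asks only for a topological reduction of the frame bundle, or the question whether the manifolds
of Theorem~\ref{thm:six} carry Einstein metrics.

The closest earlier construction is that of Joyce and Karigiannis \cite{JK21}, who glue families
of Eguchi--Hanson spaces along three-dimensional strata to obtain exact $G_2$-metrics. Their
families are constrained by a linear first-order equation. Brendle and Kapouleas \cite{BK17}
obtain almost Ricci-flat metrics from $T^4/{\pm1}$ by reversing the orientations of some of the
bubbles; our bubbles in Theorem~\ref{thm:main} all have the same orientation, which keeps $M$
spin. Pull-backs of twistor families under holomorphic maps to $S^2$ are studied in
\cite{LeB17,LZ16}. Those families are smoothly trivial, whereas ours are not.

The external inputs are the Eguchi--Hanson metric \cite{EH79}; standard curvature formulas
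\cite{Bes87,Lot10}; K3 surfaces and their Ricci-flat metrics \cite{Huy16,Yau78}; the harmonicity
of holomorphic maps between K\"ahler manifolds \cite{ES64}; and the theory of harmonic and
parallel spinors \cite{Hit74,LM89,Wan89}.

\section{Geometric Preliminaries}\label{sec:prelim}

This section sets up the notation, lists the curvature formulas that we quote, and describes the
Eguchi--Hanson space.

\subsection{Conventions}\label{sec:conventions}

Manifolds are smooth and connected. We write $\Delta=\tr\nabla^2$, and
$\alpha\beta=\frac12(\alpha\otimes\beta+\beta\otimes\alpha)$ for one-forms $\alpha,\beta$. The
index $\mu$ runs over $1,2,3$, and the indices $c,d$ run over $2,3$. The letter $C$ denotes
constants that may depend on $g_B$, $g_Z$ and the maps $\zeta_j$, but not on the gluing parameters
$a$ and $\delta$.

Let $\HH$ be the quaternions, with imaginary units $\bi=\bi_1,\bi_2,\bi_3$, and let $S^2$ be the
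sphere of unit imaginary quaternions. For a function $y$ with values in $\HH\setminus\{0\}$,
defined up to sign, put $r=|y|$ and define one-forms $\sigma_\mu=\sigma_\mu(y)$ by
\[
dy\,y^{-1}=\frac{dr}r+\sigma(y),\qquad \sigma(y)=\sum_\mu\sigma_\mu\bi_\mu .
\]
Then $r^2\sigma_\mu=\langle dy,\bi_\mu y\rangle$ and $|dy|^2=dr^2+r^2\sum_\mu\sigma_\mu^2$.
Moreover $d\sigma_1=2\sigma_2\wedge\sigma_3$, and cyclically. For a function $p$ with values in
the unit quaternions,
\begin{equation}\label{eq:gauge}
\sigma(py)=dp\,p^{-1}+p\,\sigma(y)\,p^{-1}.
\end{equation}

\subsection{Variations of the Ricci Tensor}\label{sec:variations}

We write $\Ric'(h)$ for the derivative of $\Ric(g+\epsilon h)$ at $\epsilon=0$. The following
formulas are standard; see \cite[Chapters~1, 2 and~9]{Bes87}, and \cite[Section~4]{Lot10} for the
exact form of the last one.

\begin{enumerate}[label=\textup{(V\arabic*)},leftmargin=3em]
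\item\label{V:general} \emph{General variations.} The difference $\Ric(g+h)-\Ric(g)$ is a
universal linear combination of contractions of $(g+h)^{-1}\otimes\nabla^2h$ and of
$(g+h)^{-1}\otimes(g+h)^{-1}\otimes\nabla h\otimes\nabla h$, where $\nabla$ is the connection of
$g$. Its linear part is
\[
2\Ric'(h)_{ij}=\nabla^q\nabla_ih_{qj}+\nabla^q\nabla_jh_{qi}-\Delta h_{ij}-\nabla_i\nabla_j\tr h .
\]
In dimension four this gives $\Ric'(wg)=-\nabla^2w-\frac12(\Delta w)g$ for a function $w$.

\item\label{V:kahler} \emph{K\"ahler variations.} Let $(g,J)$ be K\"ahler, and put
$h^J:=\frac12(h+h(J\cdot,J\cdot))$. For every function $\psi$,
\[
\Ric'\bigl((\nabla^2\psi)^J\bigr)=-\tfrac12(\nabla^2\Delta\psi)^J .
\]

\item\label{V:kk} \emph{Kaluza--Klein metrics.} Let $(Y,g)$ be Ricci-flat. Let
$\beta^1,\dots,\beta^m$ be one-forms, $h$ a symmetric two-tensor and $P$ a symmetric matrix of
functions on $Y$, and put $\Omega^\alpha:=d\beta^\alpha$. On $\R^m\times Y$ consider
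\[
g_\epsilon=\sum_{\alpha,\gamma}(\delta_{\alpha\gamma}+\epsilon^2P_{\alpha\gamma})
(dt^\alpha+\epsilon\beta^\alpha)(dt^\gamma+\epsilon\beta^\gamma)+g+\epsilon^2h .
\]
Use the frame formed by the vectors $\partial/\partial t^\alpha$ and the horizontal lifts of a
frame of $Y$. At each point, up to terms of order $\epsilon^3$, the Ricci tensor of $g_\epsilon$
has the components
\begin{align*}
\Ric_{\alpha\gamma}&=\epsilon^2\bigl(-\tfrac12\Delta P_{\alpha\gamma}
  +\tfrac14\Omega^\alpha_{ij}\Omega^{\gamma\,ij}\bigr),\qquad
\Ric_{\alpha i}=\tfrac12\epsilon\,\nabla^q\Omega^\alpha_{iq},\\
\Ric_{ij}&=\epsilon^2\Bigl(\Ric'(h)_{ij}-\tfrac12\nabla_i\nabla_j\tr P
  -\tfrac12\sum_\alpha\Omega^\alpha_{iq}\,\Omega^{\alpha}_j{}^{q}\Bigr).
\end{align*}
\end{enumerate}

\subsection{The Eguchi--Hanson Space}\label{sec:EH}

Let $Y$ be obtained from $\{y\in\HH:|y|\ge1\}/{\pm1}$ by collapsing each circle
$\{e^{\bi\varphi}y\}$ with $|y|=1$ to a point. These points form a two-sphere $\Sigma$. Put
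$f:=(1-r^{-4})^{1/2}$ and
\[
e^0:=\frac{dr}f,\quad e^1:=rf\sigma_1,\quad e^2:=r\sigma_2,\quad e^3:=r\sigma_3,\qquad
g_Y:=\sum_{i=0}^3(e^i)^2 .
\]
We use the following facts \cite{EH79}. The space $Y$ is the blow-up of $\HH/{\pm1}$ for the
complex structure given by left multiplication with $\bi$. As a smooth manifold it is $T^*S^2$,
with zero section $\Sigma$ and fibre norm $(r^4-1)^{1/2}$; in particular
\[
u:=\tfrac12r^2
\]
is smooth. The metric $g_Y$ extends smoothly over $\Sigma$. It is hyperk\"ahler, hence
Ricci-flat, with the parallel K\"ahler forms
\begin{gather*}
\omega_1=e^0\wedge e^1+e^2\wedge e^3,\qquad \omega_2=e^0\wedge e^2+e^3\wedge e^1,\\
\omega_3=e^0\wedge e^3+e^1\wedge e^2 .
\end{gather*}
Let $J_\mu$ be the complex structures with $\omega_\mu=g_Y(J_\mu\cdot,\cdot)$. The circle action
$y\mapsto e^{\bi\varphi}y$ is isometric. It fixes $\Sigma$ pointwise and rotates the normal planes
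of $\Sigma$ through the angle $2\varphi$. We denote its generator by $V$, and we put
\[
A_1:=r^2f^2\sigma_1=g_Y(V,\cdot),\qquad A_2:=r^2f\sigma_2,\qquad A_3:=r^2f\sigma_3 .
\]
The vector fields dual to $A_2$ and $A_3$ generate the square-integrable deformations of $g_Y$
that rotate it at infinity; compare \cite{Biq13} and \cite[Section~2]{BK17}.

\begin{lemma}[Potentials]\label{lem:potentials}
The forms $A_\mu$ are smooth on $Y$ and divergence-free. Moreover
\[
dA_c=2\omega_c,\qquad (\nabla^2u)^{J_c}=g_Y\quad(c=2,3),\qquad \Delta u=4 .
\]
\end{lemma}
\begin{proof}
Since $du=rf\,e^0$, we have $A_\mu=rf\,e^\mu=\omega_\mu(\nabla u,\cdot)$. So $A_\mu$ is smooth.
Its divergence is a contraction of the skew form $\omega_\mu$ with $\nabla^2u$, and vanishes. From
$(r^2f)'=2r/f$ we get
\[
dA_2=\frac{2r}f\,dr\wedge\sigma_2+2r^2f\,\sigma_3\wedge\sigma_1=2\omega_2,
\]
and likewise $dA_3=2\omega_3$. As $\omega_c$ is parallel, for tangent vectors $\xi,\xi'$ we have
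\[
dA_c(\xi,J_c\xi')=\nabla^2u(\xi,\xi')+\nabla^2u(J_c\xi,J_c\xi').
\]
The left-hand side is $2g_Y(\xi,\xi')$. This is the second identity, and its trace is the third.
\end{proof}

\section{Two Deformations of the Eguchi--Hanson Metric}\label{sec:deformations}

We solve the two model problems needed for the gluing. The first accounts for the rotation of the
bubble, and the second for the Einstein constant.

\subsection{Rotation at Constant Speed}\label{sec:rotation}

Give $\R^m\times Y$ the Ricci-flat product metric $\bar g:=|dt|^2+g_Y$.

\begin{lemma}[The Rotating Bubble]\label{lem:rotation}
Let $\nu_2,\nu_3$ be constant one-forms on $\R^m$, let $\Theta:=|\nu_2|^2+|\nu_3|^2$, and put
\begin{equation}\label{eq:h12}
h_1:=-2\sum_c\nu_cA_c,\qquad
h_2:=r^2\sum_c\nu_c^2+\sum_{c,d}\langle\nu_c,\nu_d\rangle A_cA_d-\Theta u\,g_Y .
\end{equation}
Then $\Ric(\bar g+\epsilon h_1+\epsilon^2h_2)=O(\epsilon^3)$ at every point.
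\end{lemma}
\begin{proof}
Write $\nu_c=\sum_\alpha\nu_{c\alpha}\,dt^\alpha$. Up to terms of order $\epsilon^3$ the given
metric is the metric $g_\epsilon$ of \ref{V:kk} for
\[
\beta^\alpha=-\sum_c\nu_{c\alpha}A_c,\qquad
P_{\alpha\gamma}=2u\sum_c\nu_{c\alpha}\nu_{c\gamma},\qquad h=-\Theta u\,g_Y .
\]
By Lemma~\ref{lem:potentials} the forms $\Omega^\alpha=-2\sum_c\nu_{c\alpha}\omega_c$ are
parallel, so the mixed components in \ref{V:kk} vanish. Since
$(\omega_c)_{ij}(\omega_d)^{ij}=4\delta_{cd}$ and $\Delta u=4$,
\[
\tfrac14\Omega^\alpha_{ij}\Omega^{\gamma\,ij}=4\sum_c\nu_{c\alpha}\nu_{c\gamma}
=\tfrac12\Delta P_{\alpha\gamma},
\]
so the components $\Ric_{\alpha\gamma}$ vanish. The complex structures $J_2$ and $J_3$
anticommute, which gives $\sum_\alpha\Omega^\alpha_{iq}\Omega^\alpha_j{}^q=4\Theta\,(g_Y)_{ij}$.
By \ref{V:general} we have $\Ric'(h)=\Theta\nabla^2u+2\Theta g_Y$, and $\tr P=2\Theta u$. Hence
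the coefficient of $\epsilon^2$ in the remaining components is
\[
(\Theta\nabla^2u+2\Theta g_Y)-\Theta\nabla^2u-2\Theta g_Y=0 .\qedhere
\]
\end{proof}

When the speed of rotation varies, terms of the following kind appear in addition.

\begin{lemma}[Acceleration Terms]\label{lem:acceleration}
Let $\tau$ be a one-form on $\R^m$ whose coefficients are linear functions of $t$. If $\mu=1$, or
if $\dv\tau=0$, then $\Ric'(\tau A_\mu)=0$ along $\{0\}\times Y$.
\end{lemma}
\begin{proof}
Put $h:=2\tau A_\mu$. This tensor is trace-free, and $h$ and $\Delta h=2\tau\,\Delta A_\mu$ vanish
at $t=0$. In particular the second covariant derivatives of $h$ commute there. By
Lemma~\ref{lem:potentials} we have $\dv h=(\dv\tau)A_\mu$, and $\dv\tau$ is constant. So at $t=0$
formula \ref{V:general} reads
\[
2\Ric'(h)_{ij}=(\dv\tau)\bigl(\nabla_i(A_\mu)_j+\nabla_j(A_\mu)_i\bigr).
\]
For $\mu=1$ the bracket vanishes, because $V$ is a Killing field.
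\end{proof}

\subsection{The Einstein Constant}\label{sec:constant}

The next lemma is needed only when $\lambda\ne0$.

\begin{lemma}[Changing the Einstein Constant]\label{lem:constant}
There is a smooth symmetric two-tensor $T$ on $Y$, invariant under the circle action, with
$\Ric'(T)=g_Y$. It has the form
\[
T=-r^2\bigl(\kappa_0(e^0)^2+\kappa_1(e^1)^2+\tfrac14(e^2)^2+\tfrac14(e^3)^2\bigr),
\]
where $\kappa_0$ and $\kappa_1$ are rational functions of $r$ with the limits $\frac13$ and
$\frac16$ at infinity.
\end{lemma}
\begin{proof}
Let $\psi:=\frac1{48}r^4+\frac1{24}\log(1+r^2)$, a smooth function on $Y$. Then
$r^3f^2\psi'=\frac1{12}(r^6-1)$, so $\Delta\psi=r^{-3}(r^3f^2\psi')'=u$. Put
\[
T:=-(\nabla^2\psi)^{J_2}-(\nabla^2\psi)^{J_3}.
\]
By \ref{V:kahler} and Lemma~\ref{lem:potentials},
$\Ric'(T)=\frac12\sum_c(\nabla^2u)^{J_c}=g_Y$. The Hessian of $\psi$ is diagonal in the coframe
$e^i$, with the entries
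\[
\psi_0=f^2\psi''+ff'\psi',\qquad \psi_1=(f^2/r+ff')\psi',\qquad \psi_2=\psi_3=f^2\psi'/r .
\]
So $-T$ is diagonal with the entries $\psi_0+\psi_2$, $\psi_1+\psi_2$, $\frac12\Delta\psi$ and
$\frac12\Delta\psi$. The functions $\psi_0/r^2$, $\psi_1/r^2$ and $\psi_2/r^2$ are rational and
tend to $\frac14$, $\frac1{12}$ and $\frac1{12}$. This gives the stated form, which is invariant
under the circle action.
\end{proof}

The functions $f$, $\kappa_0$ and $\kappa_1$ are smooth in $1/r$ near $r=\infty$. By scaling, and
by compactness where $r$ is bounded, we therefore have on all of $Y$
\begin{equation}\label{eq:growth}
r^j|\nabla^jA_\mu|\le Cr,\qquad r^j|\nabla^ju|+r^j|\nabla^jT|\le Cr^2\qquad(j=0,1,2).
\end{equation}

\section{Twisted Resolutions and Their Metrics}\label{sec:gluing}

We define the resolution, write down a metric near its exceptional set, and join this metric to
$g_X$. The construction takes place near each singular point of $Z$ separately. We fix one of
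them and write $\zeta$ for its map.

\subsection{The Bundle of Bubbles}\label{sec:bundle}

A \emph{lift} of $\zeta$ over an open set $U\subset B$ is a smooth map $p$ from $U$ to the unit
quaternions with $p^{-1}\bi p=\zeta$. The lifts are the local sections of the pull-back of the
Hopf bundle, and two of them are locally related by $p'=e^{\bi\varphi}p$ for a function $\varphi$.
Let $\cY\to B$ be the bundle obtained from the products $U\times Y$ by the transition maps
$y'=e^{\bi\varphi}y$. The function $r$ is defined on $\cY$. For $a>0$ the formula
\begin{equation}\label{eq:identification}
x=a\,p^{-1}y,\qquad s:=|x|=ar,
\end{equation}
does not depend on the lift, and it identifies $\{r>1\}\subset\cY$ with
$B\times(\{|x|>a\}/{\pm1})$.

\begin{definition}[Twisted Resolutions]\label{def:resolution}
Choose normal coordinates $x\in\HH/{\pm1}$, $|x|<s_0$, about each singular point of $Z$, with
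disjoint domains, and let $0<a<s_0$. At each singular point remove $B\times\{s\le a\}$ from
$B\times Z$, and attach the subset $\{r<s_0/a\}$ of the corresponding bundle $\cY$ by
\eqref{eq:identification}. The closed manifold $M$ so obtained is the \emph{twisted resolution} of
$B\times Z$.
\end{definition}

A change of $a$ amounts to a radial reparametrization, so it does not change the diffeomorphism
type of $M$. The projection $M\to B$ is a smooth fibre bundle.

For a lift $p$ define one-forms $\theta_\mu$ on $U$ by
\[
\theta:=dp\,p^{-1}=\sum_\mu\theta_\mu\bi_\mu .
\]
By \eqref{eq:gauge}, a change of the lift adds $d\varphi$ to both $\theta_1$ and $\sigma_1$, and it
rotates the pairs $(\theta_2,\theta_3)$ and $(\sigma_2,\sigma_3)$ through the same angle. The next
lemma is the only place where the harmonic map equation enters.

\begin{lemma}[Harmonic Maps in an Adapted Lift]\label{lem:harmonic}
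Near every $b_0\in B$ there is a lift with $\theta_1(b_0)=0$ whose derivatives of each order are
bounded independently of $b_0$. If $\zeta$ is harmonic, such a lift satisfies
$\dv\theta_2(b_0)=\dv\theta_3(b_0)=0$.
\end{lemma}
\begin{proof}
Fix finitely many lifts whose domains cover $B$. Multiplying one of them by $e^{\bi\varphi}$, where
$\varphi$ is a suitable linear function of normal coordinates at $b_0$, gives the first assertion.
In these coordinates put $\theta_{(\alpha)}:=\theta(\partial_\alpha)$. Then
$\partial_\alpha\zeta=p^{-1}[\bi,\theta_{(\alpha)}]p$, and at $b_0$
\[
p\,(\Delta\zeta)\,p^{-1}=[\bi,\dv\theta]
+\sum_\alpha\bigl[[\bi,\theta_{(\alpha)}],\theta_{(\alpha)}\bigr].
\]
There each $\theta_{(\alpha)}$ anticommutes with $\bi$, so the sum equals
$-4\sum_\alpha|\theta_{(\alpha)}|^2\,\bi$. The first term is
$2(\dv\theta_2)\bi_3-2(\dv\theta_3)\bi_2$. It vanishes, since for a harmonic map $\Delta\zeta$ is
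a multiple of $\zeta$.
\end{proof}

\subsection{The Inner Metric}\label{sec:inner}

From now on we assume the hypotheses of Theorem~\ref{thm:resolution}. For a circle-invariant
symmetric two-tensor $S$ on $Y$ put
\[
\widehat S:=S-2\theta_1\,S(V,\cdot)+S(V,V)\,\theta_1^2 .
\]
Away from $\Sigma$ this replaces $\sigma_1$ by $\hat\sigma_1:=\sigma_1-\theta_1$. Let
$\Theta:=|\theta_2|^2+|\theta_3|^2$, with the inner products taken in $g_B$.

\begin{definition}[The Inner Metric]\label{def:inner}
For $a>0$ let
\begin{equation}\label{eq:inner}
\begin{aligned}
G_a:=g_B&+a^2\Bigl(\widehat g_Y-2\sum_c\theta_cA_c+r^2\sum_c\theta_c^2\Bigr)\\
&+a^4\Bigl(\sum_{c,d}\langle\theta_c,\theta_d\rangle A_cA_d-\Theta u\,\widehat g_Y
+\lambda\widehat T\Bigr).
\end{aligned}
\end{equation}
\end{definition}

Each term is smooth on $U\times Y$. By the transformation rules of Section~\ref{sec:bundle}, each
is independent of the lift on the dense set $\{r>1\}$. Hence $G_a$ is a smooth tensor on $\cY$.
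The following estimate is uniform from the exceptional spheres out to a distance that does not
depend on $a$.

\begin{proposition}[The Inner Estimate]\label{prop:inner}
There is $s_1>0$ such that, for all $0<a\le s_1$, the tensor $G_a$ is positive definite on
$\{ar\le s_1\}$ and satisfies there
\[
\bigl|G_a-(g_B+a^2\widehat g_Y)\bigr|_{G_a}\le C\,ar,\qquad
|\Ric(G_a)-\lambda G_a|_{G_a}\le C\,ar .
\]
\end{proposition}
\begin{proof}
\emph{Rescaling.} Fix $b_0\in B$, with normal coordinates $b\in\R^m$ and the lift of
Lemma~\ref{lem:harmonic}, and fix $y_0\in Y$. Put $R:=r(y_0)$ and $\eta:=aR$, and assume
$\eta\le1$. We use the coordinates $t=b/a$ and the product metric $\bar g=|dt|^2+g_Y$. Write
$S=O^*(\varrho)$ if
\[
R^j|\nabla^jS|_{\bar g}\le C\varrho\quad\text{at the point }(0,y_0),\qquad j=0,1,2 .
\]
These bounds multiply under tensor products. By \eqref{eq:growth}, $A_\mu=O^*(R)$, while $u$ and
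$T$ are $O^*(R^2)$. Each derivative in $t$ of a function on $B$ produces a factor $a$. So a
function on $B$ with bounded derivatives that vanishes to order $j$ at $b_0$ is $O^*(\eta^j)$.

\emph{Expansion of the metric.} Taylor's formula on $B$ gives
\[
a^{-2}g_B=|dt|^2+a^2\gamma+O^*(\eta^3),\qquad
\theta_\mu=a\nu_\mu+a^2\tau_\mu+O^*(a\eta^2).
\]
Here the coefficients of $\nu_\mu$, $\tau_\mu$ and $\gamma$ are homogeneous polynomials in $t$ of
degrees $0$, $1$ and $2$, independent of $a$. By Lemma~\ref{lem:harmonic} we have $\nu_1=0$ and
$\dv\tau_2=\dv\tau_3=0$. Substitution in \eqref{eq:inner} yields
\begin{equation}\label{eq:expansion}
a^{-2}G_a=\bar g+ah_1+a^2(h_2+h_2')+O^*(\eta^3),\qquad
h_2':=\gamma-2\sum_\mu\tau_\mu A_\mu+\lambda T,
\end{equation}
with the tensors $h_1$ and $h_2$ of \eqref{eq:h12}. Moreover $ah_1=O^*(\eta)$, and $a^2h_2$ and
$a^2h_2'$ are $O^*(\eta^2)$. At the point $(0,y_0)$ we have $g_B+a^2\widehat g_Y=a^2\bar g$. This
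proves the positivity and the first inequality for small $\eta$.

\emph{Expansion of the Ricci tensor.} By \ref{V:general}, the components of $R^2\Ric(\bar g+h)$ in
an orthonormal frame at $(0,y_0)$ are fixed rational functions of the components of $h$,
$R\nabla h$ and $R^2\nabla^2h$, and these functions are smooth near zero. So \eqref{eq:expansion}
and the scale invariance of the Ricci tensor give
\begin{equation}\label{eq:taylor}
\bigl|\Ric(G_a)-a\rho_1-a^2\rho_2\bigr|_{\bar g}\le CR^{-2}\eta^3=Ca^2\eta
\qquad\text{at }(0,y_0),
\end{equation}
where $\rho_1$ and $\rho_2$ are the coefficients of $\epsilon$ and $\epsilon^2$ in
$\Ric(\bar g+\epsilon h_1+\epsilon^2(h_2+h_2'))$. By Lemma~\ref{lem:rotation} we have $\rho_1=0$
and $\rho_2=\Ric'(h_2')$.

We evaluate the three parts of $\Ric'(h_2')$ at $t=0$. Since $\gamma$ is the quadratic term of
$g_B$ in normal coordinates and $\Ric(g_B)=\lambda g_B$, we have $\Ric'(\gamma)=\lambda|dt|^2$.
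The terms $\tau_\mu A_\mu$ contribute nothing, by Lemma~\ref{lem:acceleration}. Finally
$\Ric'(\lambda T)=\lambda g_Y$, by Lemma~\ref{lem:constant}. Thus $\rho_2=\lambda\bar g$. On
two-tensors the norm of $G_a$ is comparable to $a^{-2}$ times that of $\bar g$, so
\eqref{eq:taylor} gives $|\Ric(G_a)-\lambda a^2\bar g|_{G_a}\le C\eta$. Together with the first
inequality this proves the second.
\end{proof}

\subsection{The Outer Limit and the Cut-Off}\label{sec:outer}

By \eqref{eq:identification} we regard $G_a$ as a tensor on the set $\{s>a\}$ in
$B\times(\HH/{\pm1})$. Derivatives and norms in this subsection are those of $g_X$.

\begin{lemma}[The Outer Limit]\label{lem:outer}
As $a\to0$ the tensors $G_a$ converge, smoothly on compact subsets of $\{s>0\}$, to a tensor
$G_0$. For small $s$, the difference $W:=G_0-g_X$ satisfies
\[
|\nabla^jW|\le Cs^{2-j}\quad(j=0,1,2),\qquad\text{and}\qquad|\Ric(G_0)-\lambda G_0|\le Cs .
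\]
\end{lemma}
\begin{proof}
In the coordinates $(b,x)$ we have $\sigma_\mu=\sigma_\mu(px)$, which does not depend on $a$. After
the substitution $r=s/a$, formula \eqref{eq:inner} depends on $a$ only through $f$, $\kappa_0$ and
$\kappa_1$. These converge smoothly to $1$, $\frac13$ and $\frac16$. With
\[
\Gamma:=ds^2+s^2(\hat\sigma_1^2+\sigma_2^2+\sigma_3^2)=|d(px)-\theta_1\bi px|^2,
\]
the first line of \eqref{eq:inner} tends to
\[
g_B+\Gamma-2s^2\sum_c\theta_c\sigma_c+s^2\sum_c\theta_c^2
=g_B+ds^2+s^2\sum_\mu(\sigma_\mu-\theta_\mu)^2=g_B+|dx|^2,
\]
where the last step uses \eqref{eq:gauge}. The second line tends to
\[
Q:=\sum_{c,d}\langle\theta_c,\theta_d\rangle(s^2\sigma_c)(s^2\sigma_d)
-\Bigl(\frac\Theta2+\frac\lambda4\Bigr)s^2\Gamma
-\frac\lambda{12}\bigl((s\,ds)^2-(s^2\hat\sigma_1)^2\bigr).
\]
The tensor $\Gamma$ is smooth on $U\times\HH$. So are the one-forms $s\,ds$,
$s^2\sigma_\mu=\langle d(px),\bi_\mu px\rangle$ and $s^2\hat\sigma_1$, and they vanish at $x=0$.
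Hence $Q$ is smooth on $B\times\HH$ and vanishes to second order along $B\times\{0\}$. The same is
true of $g_Z-|dx|^2$, because the coordinates are normal. This gives the bounds on $W$. In
particular $G_0$ is a metric for small $s$, and the last inequality is the limit of
Proposition~\ref{prop:inner}.
\end{proof}

Fix a smooth function $\chi\colon\R\to[0,1]$ that vanishes on $(-\infty,1]$ and equals $1$ on
$[2,\infty)$. For small $\delta>0$ put
\[
\chi_\delta:=\chi\Bigl(\frac{\log s}{\log\delta}\Bigr).
\]
Then $\chi_\delta=1$ for $s\le\delta^2$ and $\chi_\delta=0$ for $s\ge\delta$, and
$|\nabla^j\chi_\delta|\le Cs^{-j}/|\log\delta|$ for $j=1,2$.

\begin{lemma}[Logarithmic Interpolation]\label{lem:cutoff}
For small $\delta$, the metric $g_\delta:=g_X+\chi_\delta W$ satisfies, on $\{0<s\le\delta\}$,
\[
|g_\delta-g_X|\le C\delta^2,\qquad|\Ric(g_\delta)-\lambda g_\delta|\le\frac C{|\log\delta|}.
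\]
\end{lemma}
\begin{proof}
The first bound follows from Lemma~\ref{lem:outer}. Let $h$ be a tensor with
$|\nabla^jh|\le Cs^{2-j}$ for $j=0,1,2$. Since $\Ric(g_X)=\lambda g_X$, formula \ref{V:general}
gives
\[
\Ric(g_X+h)-\lambda(g_X+h)=L(\nabla^2h)+O(s^2),
\]
where $L$ is a fixed linear combination of contractions with $g_X$. For $h=W$ we conclude from
Lemma~\ref{lem:outer} that $L(\nabla^2W)=O(s)$. The tensor $h=\chi_\delta W$ satisfies the same
bounds as $W$, and
\[
|\nabla^2(\chi_\delta W)-\chi_\delta\nabla^2W|
\le2|\nabla\chi_\delta||\nabla W|+|\nabla^2\chi_\delta||W|\le\frac C{|\log\delta|}.
\]
So the error in the Einstein equation for $g_\delta$ is at most $C(\delta+1/|\log\delta|)$.
\end{proof}

\subsection{Proof of the Resolution Theorem}\label{sec:proofresolution}

We choose the cut-off first, and the size of the bubbles afterwards.

\begin{proof}[Proof of Theorem~\ref{thm:resolution}]
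Let $\delta<\min\{s_0,s_1,\varepsilon\}$ be small and let $a<\delta^2$. Form $M$ with the
parameter $a$. Near each singular point of $Z$ put
\[
g:=\begin{cases}
G_a&\text{where }ar\le\delta^2,\\
\chi_\delta G_a+(1-\chi_\delta)g_X&\text{where }\delta^2\le s\le\delta,
\end{cases}
\]
and put $g:=g_X$ on the rest of $M$. This is a smooth metric.

\emph{Curvature.} On $\{ar\le\delta^2\}$ we have $|\Ric(g)-\lambda g|\le C\delta^2$, by
Proposition~\ref{prop:inner}. On the compact set $\{\delta^2\le s\le\delta\}$ the metric $g$
converges smoothly to $g_\delta$ as $a\to0$, by Lemma~\ref{lem:outer}. So if $a$ is small in terms
of $\delta$, both bounds of Lemma~\ref{lem:cutoff} hold there for $g$, with $2C$ in place of $C$.
Elsewhere $g$ is Einstein. Hence $\sup_M|\Ric(g)-\lambda g|\le C/|\log\delta|$.

\emph{Volume and diameter.} On $\{ar\le\delta^2\}$ the metric is uniformly comparable to
$g_B+a^2\widehat g_Y$, by Proposition~\ref{prop:inner}. So this set has volume at most
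$C\delta^8$. Each of its points is joined to $\{s=\delta^2\}$ by a radial path of length at most
$Ca\int_1^{\delta^2/a}dr/f\le C\delta^2$. The remaining part of $M$ is $B\times Z_\delta$, where
$Z_\delta$ is the complement of the balls of radius $\delta^2$ about the singular points, and
there $|g-g_X|\le C\delta^2$. A shortest path in $Z$ between two points of $Z_\delta$ can be led
around these balls at the cost of a length $C\delta^2$. Thus
$|\vol(M,g)-\vol X|\le C\delta^2$ and $\diam(M,g)\le\diam X+C\delta^2$. It remains to take
$\delta$ small.
\end{proof}

\section{Cohomology and Holonomy}\label{sec:topology}

We compute the effect of the twist on the cohomology ring, and compare the result with the
restriction imposed by non-negative scalar curvature.

\subsection{The Cohomology of a Twisted Resolution}\label{sec:cohomology}

From now on only the first bubble is twisted: $\zeta_1=\zeta$, and $\zeta_j$ is the constant $\bi$
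for $j\ge2$. Let $E\to S^2$ be the resolution in the case where $B=S^2$ and $\zeta$ is the
identity. By construction, the resolution for general $B$ and $\zeta$ is the pull-back
$M=\zeta^*E$. Let $F$ be the fibre of $E$ over $\bi$, and assume that $B$ and $F$ are simply
connected. Then $E$ and $M$ are simply connected.

Let $w$ generate $H^2(S^2;\Z)$ and put $\xi:=\zeta^*w\in H^2(B;\Z)$. The exceptional spheres over
$z_j$ form a submanifold $D_j\subset E$. Since the circle action fixes $\Sigma$ pointwise,
$D_j=S^2\times\Sigma$. Let $\mathsf d_j\in H^2(E;\Z)$ be its Poincar\'e dual, for some
orientation. We keep the same symbols for pull-backs of classes to $M$.

\begin{proposition}[The Twist in Cohomology]\label{prop:cohomology}
The integral cohomology groups of $M$ are those of $B\times F$. Let $\K$ be a field of
characteristic different from $2$.
\begin{enumerate}[label=\textup{(\roman*)}]
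\item The classes $\mathsf d_1,\dots,\mathsf d_l$ are linearly independent in $H^2(M;\K)$, and
$\mathsf d_i\mathsf d_j=0$ for $i\ne j$.
\item We have $\mathsf d_j^3=0$ for $j\ge2$, and $\mathsf d_1^3=\pm8\,\xi\,\mathsf v$, where
$\mathsf v\in H^4(M;\Z)$ restricts to a generator on the fibres. In particular, if $\xi\ne0$ in
$H^2(B;\K)$, then $\mathsf d_1^3\ne0$ in $H^6(M;\K)$.
\item If $\xi=0$ in $H^2(B;\K)$, then $H^*(M;\K)\cong H^*(B\times F;\K)$ as graded rings.
\item If $B$ and $F$ are spin, then $M$ is spin and $\Ah(M)=\Ah(B)\Ah(F)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The cohomology of $F$ is free and lies in even degrees, so the spectral sequence of $E\to S^2$
degenerates. Thus a basis of $H^*(F;\Z)$ extends to classes on $E$; let $\mathsf v$ be the one of
degree four. By the Leray--Hirsch theorem their pull-backs form a basis of $H^*(M)$ over $H^*(B)$,
with coefficients in $\Z$ or in $\K$. This gives the first assertion and an isomorphism of rings
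\begin{equation}\label{eq:LH}
H^*(M)\cong H^*(B)\otimes_{H^*(S^2)}H^*(E).
\end{equation}

(i) The submanifolds $D_j$ are disjoint. They meet $F$ in spheres of self-intersection $\pm2$, so
the restrictions of the classes $\mathsf d_j$ to $F$ are linearly independent over $\K$.

(ii) The number $\int_E\mathsf d_j^3$ is the integral over $D_j=S^2\times\Sigma$ of the square of
the normal Euler class. On $\Sigma$ the Euler number is $\pm2$. On the factor $S^2$ it is $0$ for
$j\ge2$. For $j=1$ the normal bundle over this factor is associated with the Hopf bundle through
the rotation by the double angle, so its Euler number is $\pm2$. Hence $\int_E\mathsf d_j^3=0$ for
$j\ge2$, and $\int_E\mathsf d_1^3=\pm8$. As $w\mathsf v$ generates $H^6(E;\Z)$, the formulas
follow by pull-back. The last claim holds because $\mathsf v$ belongs to a basis over $H^*(B;\K)$.

(iii) In this case \eqref{eq:LH} is the tensor product over $\K$ of $H^*(B;\K)$ with
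$H^*(E;\K)/(w)\cong H^*(F;\K)$.

(iv) Let $\mathcal V\to E$ be the tangent bundle along the fibres. The group $H_2(E;\Z/2)$ is
generated by classes from $F$ and by a section $S^2\times\{z\}$, where $z\in Z$ lies outside the
coordinate balls. The bundle $\mathcal V$ is spin on $F$ and trivial on this section, so it is
spin. Therefore $TM\cong TB\oplus\mathcal V$ is spin. Since $\dim E=6$, the $\Ah$-class of
$\mathcal V$ is $1-p_1(\mathcal V)/24$, and its integral along the fibres is the constant
$\Ah(F)$. Integration along the fibres commutes with pull-back, so $\Ah(M)=\Ah(B)\Ah(F)$.
\end{proof}

\subsection{Products of K3 Surfaces}\label{sec:K3}

The first lemma is a known consequence of the classification of holonomy groups; compare
\cite{Fut93,Des01}. We include the argument.

\begin{lemma}[Maximal $\Ah$-Genus]\label{lem:holonomy}
Let $M$ be a closed simply connected spin manifold of dimension $4k$ with $|\Ah(M)|=2^k$. If $M$
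has a metric of non-negative scalar curvature, it is diffeomorphic to a product of $k$ K3
surfaces.
\end{lemma}
\begin{proof}
By the index theorem and the formula of Lichnerowicz, a closed spin manifold of non-negative
scalar curvature has at least $|\Ah|$ linearly independent parallel spinors, and a non-zero
parallel spinor makes the metric Ricci-flat \cite{Hit74,LM89}. By the theorem of de Rham, $M$ is
therefore a product of closed, simply connected, irreducible Ricci-flat spin manifolds $M_i$. The
$\Ah$-genus is multiplicative, so $\Ah(M_i)\ne0$ and $\dim M_i=4k_i$ for an integer $k_i\ge1$.

By \cite{Wan89}, a complete, simply connected, irreducible spin manifold of dimension $4k_i$ with
a non-zero parallel spinor has the holonomy group $\mathrm{SU}(2k_i)$, $\mathrm{Sp}(k_i)$ or, for
$k_i=2$, $\mathrm{Spin}(7)$. Its space of parallel spinors has the dimension $2$, $k_i+1$ or $1$,
respectively. Hence $|\Ah(M_i)|\le k_i+1\le2^{k_i}$, and the last inequality is strict for
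$k_i\ge2$. It follows that all $k_i$ equal $1$. A closed simply connected four-manifold with
holonomy $\mathrm{SU}(2)$ is a K3 surface.
\end{proof}

The second lemma gives a property of such products that the twist destroys.

\begin{lemma}[Annihilators in a Product]\label{lem:annihilator}
Let $\Pi$ be a product of closed simply connected four-manifolds and $\K$ a field. If
$\alpha\in H^2(\Pi;\K)$ and $\alpha^3\ne0$, then the classes $\beta\in H^2(\Pi;\K)$ with
$\alpha\beta=0$ form a space of dimension at most one.
\end{lemma}
\begin{proof}
The space $H^2(\Pi;\K)$ is the direct sum of the second cohomology groups of the factors; write
$\alpha=\sum_i\alpha_i$ and $\beta=\sum_i\beta_i$ accordingly. Since $\alpha_i^3=0$ for each $i$,
at least two components of $\alpha$ are non-zero, say $\alpha_1$ and $\alpha_2$. By the K\"unneth
formula, $\alpha\beta=0$ implies
\[
\alpha_1\otimes\beta_i+\beta_1\otimes\alpha_i=0\qquad(i\ge2).
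\]
For $i=2$ this gives $\beta_1=t\alpha_1$ with $t\in\K$. Then $\beta_i=-t\alpha_i$ for all
$i\ge2$, so $t$ determines $\beta$.
\end{proof}

\subsection{Proof of the Main Theorem}\label{sec:proofmain}

It remains to choose the base and the harmonic maps.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{The manifolds.} Let $Z:=(\HH/\Z^4)/{\pm1}$ with its flat metric. At the sixteen singular
points we use translates of the coordinate of $\HH$. Then $F$ is the Kummer K3 surface, which is
simply connected and spin, with $\Ah(F)=2$ \cite{Huy16}. Let $B$ be a product of $k-1$ K3
surfaces, each with a Ricci-flat K\"ahler metric \cite{Yau78}, where the first factor has an
elliptic fibration. For instance, it may be the Kummer surface of a product of two elliptic
curves. The fibration defines a non-constant holomorphic map $\pi\colon B\to\mathbb{CP}^1=S^2$.
The class $\xi_0:=\pi^*w$ is not zero in $H^2(B;\Q)$, because it is dual, up to sign, to a complex
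hypersurface of a K\"ahler manifold.

For $N\ge1$ let $\zeta$ be the composition of $\pi$ with the map $z\mapsto z^N$ of
$\mathbb{CP}^1$, and put $M_N:=\zeta^*E$. Then $\xi=N\xi_0$. By
Proposition~\ref{prop:cohomology}, $M_N$ is a closed simply connected spin manifold of dimension
$4k$ with property (i).

\emph{The metrics.} A holomorphic map between K\"ahler manifolds is harmonic \cite{ES64}. So
Theorem~\ref{thm:resolution} applies with $\lambda=0$. It gives (ii) for
$v:=\frac12\vol X/(\diam X)^{4k}$, a number that does not depend on $N$.

\emph{The obstruction.} Let $\K$ be a field of characteristic different from $2$ over which
$N\xi_0\ne0$. By Proposition~\ref{prop:cohomology}(i) and~(ii), the class $\mathsf d_1$ has a
non-zero cube and is annihilated by the fifteen independent classes
$\mathsf d_2,\dots,\mathsf d_{16}$. By Lemma~\ref{lem:annihilator}, the graded ring $H^*(M_N;\K)$
is not that of a product of K3 surfaces. For $\K=\Q$ this and Lemma~\ref{lem:holonomy} prove
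(iii).

\emph{Homotopy types.} The class $\xi_0$ is non-zero modulo all but finitely many primes. Let
$\ell\ne\ell'$ be odd primes outside this finite set. By Proposition~\ref{prop:cohomology}(iii),
$H^*(M_\ell;\F_\ell)$ is the ring of a product of K3 surfaces. By the preceding paragraph,
$H^*(M_{\ell'};\F_\ell)$ is not. So $M_\ell$ and $M_{\ell'}$ are not homotopy equivalent.
\end{proof}

\section{Pinched Positive Ricci Curvature in Dimension Six}\label{sec:six}

We apply the same construction to a product of a round sphere and a spherical orbifold. The
resolutions are distinguished by their cubic forms.

\begin{proof}[Proof of Theorem~\ref{thm:six}]
Let $Z$ be the quotient of the unit sphere $S^4\subset\HH\times\R$ by $(x,t)\mapsto(-x,t)$, and
let $B$ be the round two-sphere of radius $1/\sqrt3$. Both have the Einstein constant $3$, and
\[
\vol(B\times Z)=\frac{4\pi}3\cdot\frac{4\pi^2}3=\frac{16\pi^3}9 .
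\]
The orbifold $Z$ has two singular points. Its resolution $F$ is a union of two disc bundles over
$S^2$ along $\mathbb{RP}^3$, so it is simply connected and $b_2(F)=2$. For $N\ge1$ let
$\zeta(z)=z^N$ and $M_N:=\zeta^*E$. The map $\zeta$ is harmonic, and
Theorem~\ref{thm:resolution} provides the metrics. By Proposition~\ref{prop:cohomology} the
manifold $M_N$ has $b_2=3$, $b_3=0$ and torsion-free homology, and it is simply connected.

Let $\ell\ge5$ be a prime, and let $w_B$ generate $H^2(B;\Z)$. The classes $w_B$, $\mathsf d_1$
and $\mathsf d_2$ form a basis of $H^2(M_N;\F_\ell)$. We have $w_B^2=0$ and
$\int w_B\mathsf d_j^2=\pm2$. With Proposition~\ref{prop:cohomology}(i) and~(ii) this gives
\[
\int_{M_N}(t_0w_B+t_1\mathsf d_1+t_2\mathsf d_2)^3=6t_0(\pm t_1^2\pm t_2^2)\pm8N\,t_1^3 .
\]
If $\ell$ divides $N$, this polynomial is reducible over $\F_\ell$. Otherwise it has degree one in
$t_0$, with coefficients that are coprime in $\F_\ell[t_1,t_2]$, so it is irreducible. Up to sign
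and a linear change of variables, the cubic form is a homotopy invariant. Hence the manifolds
$M_\ell$, for the primes $\ell\ge5$, have pairwise different homotopy types.
\end{proof}

\end{document}
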